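\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\ngt}{\operatorname{ngt}}
\newcommand{\cg}{\operatorname{cov.gon}}
\newcommand{\cng}{\operatorname{conn.gon}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\HH}{\operatorname{H}}
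\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\numberwithin{equation}{section}

\title{The structure of varieties of bounded covering gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $n$-dimensional variety covered by curves of gonality $d$ admits a generically finite rational map, of degree bounded in terms of $n$ and $d$ alone, onto a variety which is not of general type. The same holds whenever its $d$-th symmetric product contains a sweeping subvariety which is not of general type. For surfaces this characterises bounded covering gonality, and it bounds the connecting gonality of a smooth specialisation. Assuming the Bombieri--Lang conjecture, it extends to every dimension the theorem of Abramovich--Harris and Frey on curves with infinitely many points of bounded degree.
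\end{abstract}

\maketitle

\section{Introduction}

The gonality of a curve can be generalised in two directions. One may ask for maps of low degree from a variety to a simpler one, or for curves of low gonality passing through its general point. A map of low degree to a simple variety produces such curves, by taking preimages. This paper is about the converse. We show that in any fixed dimension, a variety of general type can be covered by curves of small gonality only if it is a cover of small degree of a variety which is not of general type.

Varieties are irreducible and defined over $\bC$ unless stated otherwise, and a singular variety is of general type if a resolution is. The \textit{covering gonality} $\cg(X)$ is the least gonality of an integral curve through a general point of $X$. The \textit{connecting gonality} $\cng(X)$ is defined in the same way using two general points, and the \textit{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map to $\bP^{\dim X}$. We add one more invariant to this list.

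\begin{definition}
For a projective variety $X$ of positive dimension, $\ngt(X)$ is the least degree of a dominant generically finite rational map $X\dashrightarrow Y$ with $Y$ not of general type.
\end{definition}

Thus $\ngt(X)=1$ exactly when $X$ is not of general type, and $\ngt(X)\leq\irr(X)$. For a curve it is the least degree of a map to a curve of genus zero or one.

Covering gonality has been computed or estimated for many particular varieties, among them hypersurfaces \cite{lp}, \cite{bdelu}, symmetric products of curves \cite{bas} and the Fano surface of a cubic threefold \cite{gk}; see \cite{cm} for a survey. The main tool in these papers is that a fibre of a pencil on a covering curve satisfies the Cayley--Bacharach condition with respect to $|K_X|$. This requires good control of the canonical system, which for an arbitrary variety of general type may be empty. Our first result makes no assumption on $X$.

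\begin{theorem}\label{thmcov}
There is a function $f(n,d)$, nondecreasing in $d$, such that every smooth projective variety $X$ of dimension $n\geq1$ satisfies
$$\ngt(X)\leq f\big(n,\cg(X)\big).$$
\end{theorem}

Nothing is assumed about the genus or the degree of the covering curves, or about how many of them pass through a general point. It is natural to allow targets which are not uniruled, since a double cover of any K3 or abelian surface has covering gonality at most four.

The pencils on a covering family of $d$-gonal curves trace out a uniruled subvariety of $\Sym^dX$. All we use about this subvariety is that it is not of general type. Call a subvariety $T\subset\Sym^dX$ \textit{sweeping} if it is not contained in $X'+\Sym^{d-1}X$ for any proper closed subset $X'\subset X$.

\begin{theorem}\label{thmsym}
Let $X$ be a smooth projective variety of dimension $n\geq 1$. If $\Sym^dX$ contains a sweeping subvariety which is not of general type, then $\ngt(X)\leq f(n,d)$.
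\end{theorem}

We record two consequences. The first is an analogue of the fact that gonality does not increase on passing to the image of a curve. For curves one proves this by taking the norm of a function. The point in higher dimension is again that the degree of $W$ over $X$ plays no role.

\begin{corollary}\label{cordescent}
If $W\dashrightarrow X$ is a dominant rational map between projective varieties of dimension $n$, then $\ngt(X)\leq f(n,\ngt(W))$.
\end{corollary}

Abramovich--Harris \cite{ah} and Frey \cite{frey} deduced from the work of Faltings that a curve over a number field with infinitely many points of degree $d$ has gonality at most $2d$. Recall that the Bombieri--Lang conjecture predicts that the rational points of a positive dimensional variety of general type over a number field are not Zariski dense.

\begin{corollary}\label{corarith}
Assume the Bombieri--Lang conjecture. Let $X$ be a smooth projective geometrically irreducible variety of dimension $n\geq1$ over a number field. If the closed points of degree at most $d$ are Zariski dense in $X$, then $\ngt(X_\bC)\leq f(n,d)$.
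\end{corollary}

For surfaces Theorem \ref{thmcov} has a converse, and it also controls connecting gonality. Gounelas and Kouvidakis proved that covering gonality does not increase under specialisation. They left open what happens to connecting gonality in a smooth family, the difficulty being that connecting curves may break into chains \cite[2.2, 2.3]{gk}.

\begin{theorem}\label{thmsurf}
Let $S$ be a smooth projective surface.
\begin{enumerate}
\item We have $\frac12\cg(S)\leq\ngt(S)\leq f(2,\cg(S))$.
\item If two general points of $S$ are joined by a chain of curves of gonality at most $d$, then $\cng(S)\leq 4d\,f(2,d)$.
\item The same bound holds if $S$ is a fibre of a smooth projective family over a curve whose very general fibre has connecting gonality at most $d$.
\end{enumerate}
\end{theorem}

So a class of surfaces has bounded covering gonality if and only if its members are, birationally, covers of bounded degree of ruled, elliptic, K3 or abelian surfaces. The converse of Theorem \ref{thmcov} in dimension $n\geq3$ amounts to bounding the covering gonality of all $n$-folds which are not of general type, and we do not address it. The function $f$ given by our proof grows very quickly. We do not know whether it can be taken polynomial in $d$.

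The closest earlier structure theorem known to us is due to Chen, Lazarsfeld and Moretti \cite{clm}. They show that if $nd$ general points of $X$ lie on a $d$-gonal curve, then $X$ is dominated by a cover of degree at most $d$ of a rationally connected variety. Their conclusion concerns a variety lying above $X$, whereas we produce a map out of $X$ from curves through a single point. Criteria for the hyperbolicity of symmetric products are given in \cite{ccr} and \cite{gp}.

The paper is organised as follows. Section two collects facts on Seshadri constants, which reduce the problem to the case where a pluricanonical system has large Seshadri constant. Section three introduces heights and a measure of ramification for algebraic points over a function field. Section four contains the main geometric estimate, on divisors in $Y\times Y$ with high multiplicity along the diagonal. In section five we use it to remove ramification, and the last section contains the proofs of the theorems.

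The strategy is to regard the generic cycle of $T\subset\Sym^dX$ as an algebraic point of $X$ over $\bC(T)$. If $X$ is of general type and $T$ is not, the field of definition of this point is highly ramified, so two of its conjugates collide very often. This forces the pair into the base locus of a linear system on $X\times X$, and we show that the relevant components of this base locus are correspondences of bounded degree. These need not form an equivalence relation. We obtain a quotient of $X$ by running the argument a second time, simultaneously for all conjugates of a first approximation. The use of auxiliary divisors on a product, of Wronskians, and of the comparison between heights and discriminants is borrowed from Diophantine approximation on curves; see in particular Vojta \cite{vojta}.

\subsection*{Conventions}
Divisors have rational coefficients. We write $M\leq M'$ if $M'-M$ is $\bQ$-linearly equivalent to an effective divisor, and $M\boxtimes M'=p_1^*M+p_2^*M'$ on a product. The phrase $k\gg0$ means that $k$ is sufficiently large and divisible. When several points are called very general, this is a condition on each of them separately.

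\section{Some basic properties of Seshadri constants}

For a nef divisor $M$ on a smooth projective variety $Y$, we write
$$\eps(M)=\inf_{C\ni y}\frac{M\cdot C}{\operatorname{mult}_yC}$$
for its Seshadri constant at a very general point $y$; see \cite[Chapter 5]{pag}.

\begin{lemma}\label{sesh}
Let $M$ be nef and big.
\begin{enumerate}
\item If $M'$ is nef and $M\leq M'$, then $\eps(M)\leq\eps(M')$.
\item If $\phi:Y'\to Y$ is generically finite of degree $e$, then $\eps(M)\leq\eps(\phi^*M)\leq e\,\eps(M)$.
\item Let $y_1,\ldots,y_m$ be distinct very general points and $t$ a positive integer with $mt<\eps(M)$. For $k\gg0$, the sections of $kM$ generate $tk$-jets simultaneously at these points.
\end{enumerate}
\end{lemma}
\begin{proof}
A curve through a very general point does not lie in a given effective divisor, which gives (1). Since $\phi$ is \'etale over a general point, (2) follows by taking images and preimages of curves.

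For (3), write $M=M_0+M_1$ with $M_0$ ample and $M_1$ effective. The $y_i$ do not lie on $M_1$. On their blow up, $M-\frac{\eps(M)}m\sum E_i$ is an average of nef classes, and $M_0-t_0\sum E_i$ is ample for small $t_0>0$. Hence $M-\eta M_1-t'\sum E_i$ is ample for some rational $\eta>0$ and $t'>t$. Now apply Serre vanishing.
\end{proof}

Small Seshadri constants are explained by fibrations. This principle is due to Hwang and Keum \cite{hk}, building on Ein, K\"uchle and Lazarsfeld \cite{ekl}. We recall the argument in the form we need.

\begin{fact}(\cite[2.3]{ekl})\label{factekl}
Let $Y$ and $U$ be smooth varieties with $U$ affine, and $Z\subset Z'\subset Y\times U$ subvarieties with $Z'$ dominating $Y$. Let $M$ be a line bundle on $Y$ and $D\in|p_1^*M|$. Then there is $D'\in|p_1^*M|$ not containing $Z'$, with $\operatorname{mult}_ZD'\geq\operatorname{mult}_ZD-\operatorname{mult}_{Z'}D$.
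\end{fact}

\begin{proposition}\label{smallsesh}
Let $H$ be a big and base point free integral divisor on a smooth projective $n$-fold $X$, and let $\Lambda\geq1$ with $\eps(H)<\Lambda$. Then $X$ has a dominant generically finite rational map of degree at most $(n\Lambda)^n$ to a uniruled variety.
\end{proposition}
\begin{proof}
As in \cite[3.4]{ekl} there are a quasi-finite dominant morphism $g:U\to X$ and a family of integral curves $C_u$ with $H\cdot C_u<\Lambda\operatorname{mult}_{g(u)}C_u$. Fix a countable algebraically closed field of definition $k_0\subset\bC$. Write $k_0\langle x_0,\ldots,x_i\rangle$ for the algebraic closure of the field generated by complex points $x_0,\ldots,x_i$.

A \textit{chain} is a sequence $x_0,\ldots,x_j$ in which $x_0$ is generic over $k_0$, and $x_{i+1}$ is a point of a curve $C_u$ with $g(u)=x_i$, generic over $k_0\langle x_0,\ldots,x_i\rangle$. Let $Z_i$ be the locus of $x_i$ over $k_0\langle x_0\rangle$. Then $Z_i\subset Z_{i+1}$, the dimension grows by at most one at each step, and every $x_i$ is generic in $X$ over $k_0$. Choose a chain whose last locus $\Phi$ has the largest possible dimension $r\geq1$. Steps which do not enlarge the locus can be omitted, so we may assume that $j=r$. Put $y=x_r$.

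Let $\Phi'$ be the conjugate of $\Phi$ under any $k_0$-isomorphism $k_0\langle x_0\rangle\to k_0\langle y\rangle$ taking $x_0$ to $y$. It is the last locus of a chain starting at $y$. Choosing the points of that chain generically, we can append it to the given one. By maximality $\Phi'\subset\Phi$, so $\Phi'=\Phi$. It follows that there is a rational map $\psi$ from $X$ to its Chow variety with $\psi(x_0)=\psi(y)=[\Phi]$. As $y$ is generic on $\Phi$, the map $\psi$ is constant on $\Phi$. A general point $x$ lies on the cycle $\psi(x)$, so $\Phi$ is a general fibre of $\psi:X\dashrightarrow B$, where $B$ is the image.

We claim that $H^r\cdot\Phi\leq(r\Lambda)^r$. Otherwise, on a resolution of $\Phi$, there is for $k\gg0$ a member of $|kH|$ defined over $k_0\langle x_0\rangle$ with multiplicity greater than $kr\Lambda$ at $x_0$. Its multiplicity along $Z_r=\Phi$ is zero, so its multiplicities along some $Z_i$ and $Z_{i+1}$ differ by more than $k\Lambda$. Let $x_0$ vary in $\Phi$ and apply Fact \ref{factekl}. We get a member of $|kH|$, defined over $k_0\langle x_0\rangle$, which does not contain $Z_{i+1}$ and has multiplicity greater than $k\Lambda$ along $Z_i$. It does not contain the curve $C_u$ joining $x_i$ to $x_{i+1}$. Hence $H\cdot C_u>\Lambda\operatorname{mult}_{x_i}C_u$, a contradiction.

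Together with $\psi$, any $r+1$ general sections of $H$ define a map $X\dashrightarrow B\times\bP^r$ of degree $H^r\cdot\Phi$.
\end{proof}

\section{Preliminaries on heights and ramification}

From now on the integer $n\geq1$ is fixed.

\begin{definition}
A \textit{weighted variety} $(T,\alpha)$ is a smooth projective variety $T$, of any dimension, with a homomorphism $\Pic(T)\to\mathbb{R}$, $D\mapsto\alpha\cdot D$, which is nonnegative on effective divisors.
\end{definition}

The basic example is a movable curve class. Put $F=\bC(T)$. Given a finite extension $F'/F$, let $\phi:W\to T$ be the normalisation of $T$ in $F'$. For a Weil divisor $D$ on $W$ set
$$\deg_\alpha D=\frac{\alpha\cdot\phi_*D}{[F':F]}.$$
This vanishes on principal divisors, is nonnegative on effective ones, and is unchanged by pulling back to a larger extension. We also put
$$\delta(F')=\alpha\cdot(\text{reduced branch divisor of }\phi).$$
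The function $\delta$ increases with $F'$, is subadditive on composita, and does not change on passing to the Galois closure.

Let $Y$ be a smooth projective variety. A point $q\in Y(\overline F)$ is defined over some $F'$, and gives a map $W\dashrightarrow Y$ which is regular in codimension one. Its \textit{degree} is $[F(q):F]$, and we put $\delta(q)=\delta(F(q))$. Its \textit{height} with respect to a divisor $M$ is $h_M(q)=\deg_\alpha q^*M$. For $q\neq q'$ we let $\langle q,q'\rangle$ be the $\alpha$-degree of the divisorial part of the scheme $(q,q')^{-1}(\Delta)$, where $\Delta\subset Y\times Y$ is the diagonal. All these quantities are invariant under $\Gal(\overline F/F)$.

We call $q$ \textit{generic} if the map $W\dashrightarrow Y$ is dominant. A generic point lifts uniquely to every birational model of $Y$, and satisfies $h_M(q)\leq h_{M'}(q)$ whenever $M\leq M'$.

The first lemma says that ramification forces conjugate points to collide.

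\begin{lemma}\label{collide}
Let $F\subset F_1\subset F_2$ be finite extensions. Suppose that $F_2$ is generated over $F_1$ by a finite set $\Sigma\subset Y(\overline F)$ which is stable under $\Gal(\overline F/F_1)$. Then
$$\delta(F_2)\leq\delta(F_1)+[F_2:F]\sum_{v\neq v'\in\Sigma}\langle v,v'\rangle.$$
\end{lemma}
\begin{proof}
Let $\Gamma\subset T$ be a prime divisor which ramifies in $F_2$ but not in $F_1$. Some prime divisor $w$ above $\Gamma$ has nontrivial inertia group in the Galois extension $F_2/F_1$. A nontrivial element of this group moves some $v\in\Sigma$ to a point $v'\neq v$, and acts trivially on the residue field of $w$. So $v$ and $v'$ agree along $w$, which contributes at least $(\alpha\cdot\Gamma)/[F_2:F]$ to $\langle v,v'\rangle$. Now sum over $\Gamma$.
\end{proof}

\begin{definition}
Let $\theta\geq0$. We say that $(T,\alpha)$ is \textit{$\theta$-flat} if
$$h_{K_Y}(q)\leq\delta(q)+\theta$$
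for every smooth projective $n$-fold $Y$ and every generic $q\in Y(\overline F)$.
\end{definition}

To produce flat weights, and again in the next section, we use a theorem of Campana and P\u{a}un.

\begin{fact}(\cite[Theorem 1.3]{cp})\label{factcp}
Let $Y$ be smooth projective and $D$ a simple normal crossing divisor with coefficients in $[0,1]$ such that $K_Y+D$ is pseudoeffective. Then every quotient of a tensor power of the orbifold cotangent bundle of $(Y,D)$ has nonnegative degree on every movable class $\alpha$. In particular:
\begin{enumerate}
\item every subsheaf $\mathcal G\subset\Omega^1_Y$ satisfies $\alpha\cdot c_1(\mathcal G)\leq\alpha\cdot(K_Y+D)$;
\item if $D=0$ and $\alpha\cdot K_Y=0$, then every invertible subsheaf of a tensor power of $\Omega^1_Y$ has nonpositive degree on $\alpha$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{flat}
Let $T$ be a smooth projective variety of dimension at least $n$.
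\begin{enumerate}
\item If $\dim T=n$ and $\alpha\cdot K_T\leq\theta$, then $(T,\alpha)$ is $\theta$-flat.
\item If $T$ is not of general type, then there is a nonzero movable class $\alpha$ such that $(T,\alpha)$ is $0$-flat.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q$ be a generic point of $Y$ of degree $e$, and let $B$ be the reduced branch divisor of the corresponding cover $\phi:W\to T$. In codimension one on $W$ we have inclusions
$$q^*\cO(K_Y)\subset\Omega^n_W\subset\phi^*\big(\Omega^n_T(B)\big).$$
Pull back a nonzero rational $n$-form on $Y$ and multiply its $e$ conjugates. This gives a nonzero rational section of $\Sym^e\Omega^n_T$. The saturated invertible subsheaf $\mathcal L$ which it spans satisfies
$$\alpha\cdot\mathcal L\geq e\big(h_{K_Y}(q)-\delta(q)\big).$$
In case (1) we have $\mathcal L=\cO(eK_T)$, and we are done.

In case (2) we need $\alpha\cdot\mathcal L\leq0$. If $T$ is uniruled, take for $\alpha$ the class of a free rational curve. On a general such curve $\Omega^1_T$ is a sum of line bundles of nonpositive degree. If $T$ is not uniruled, then $K_T$ is pseudoeffective \cite{bdpp} but not big. So $\alpha\cdot K_T=0$ for some nonzero movable $\alpha$, and Fact \ref{factcp}(2) applies.
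\end{proof}

\section{Divisors with high multiplicity along the diagonal}\label{secdiag}

Let $Y$ be a smooth projective $n$-fold and $A$ a big semiample divisor with $\eps(A)>2$. It is important that no constant below depends on the denominator of $A$.

The bundle $J^k(M)$ of $k$-jets of a line bundle $M$ has graded pieces $\Sym^j\Omega^1_Y\otimes M$ for $0\leq j\leq k$. Its rank and determinant are therefore
\begin{equation}\label{detjet}
r_k=\binom{n+k}{n},\qquad\det J^k(M)=r_kM+\frac{kr_k}{n+1}K_Y.
\end{equation}
By Lemma \ref{sesh}(3), the sections of $\frac k2A$ generate $k$-jets at a very general point for $k\gg0$. A nonzero Wronskian then shows that $K_Y+\frac{n+1}2A\geq0$. Hence
$$L:=K_Y+(n+1)A\geq A.$$
The section ring of $L$ is finitely generated by \cite[1.1.2]{bchm}. It does not change if we replace $Y$ by a higher smooth model and $A$ by its pullback. After such a replacement we can, and will, assume that
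$$L=P+N,\qquad V_k:=\HH^0(Y,kP)=\HH^0(Y,kL)\quad\text{for }k\gg0,$$
where $P$ is semiample and big and $N$ is effective. We call $P$ the \textit{positive part} of $(Y,A)$. The birational morphism $Y\to\overline Y$ to the ample model of $P$ contracts $N$, so $L\cdot P^{n-1}=P^n$. Since $A$ is semiample and $A\leq L$, we have $A\leq P$. Thus $\eps(P)\geq\eps(A)$.

\begin{definition}
For $c>0$, let $S_k(c)\subset V_k\otimes V_k$ be the space of sections of $k(P\boxtimes P)$ which vanish to order at least $ck$ along $\Delta$. Let $B_c\subset Y\times Y$ be the common zero locus of the $S_k(c)$ for all $k\gg0$. A subvariety of $Y\times Y$ is \textit{dominant} if it dominates both factors.
\end{definition}

If $q\neq q'$ are points of $Y$ over a weighted variety, then pulling back a section which does not vanish at $(q,q')$ gives
\begin{equation}\label{liouville}
c\,\langle q,q'\rangle\leq h_P(q)+h_P(q')\qquad\text{whenever }(q,q')\notin B_c.
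\end{equation}
Our task is to describe $B_c$. This is easy when $c$ is small.

\begin{lemma}\label{smallc}
For $c=2^{-n-1}$, the only dominant subvariety of $B_c$ is $\Delta$. Consequently any two distinct generic points satisfy
$$\langle q,q'\rangle\leq2^{n+1}\big(h_P(q)+h_P(q')\big).$$
\end{lemma}
\begin{proof}
Let $x\neq y$ be very general, let $k\gg0$ and put $r=r_k$. Choose $2r$ sections of $kA$ whose $k$-jets at the pair $x,y$ are independent. They give sections of $p_1^*J^k(kA)\oplus p_2^*J^k(kA)$. By \eqref{detjet}, their determinant is an element of $V_{k'}\otimes V_{k'}$ with $k'=kr/(n+1)$. It does not vanish at $(x,y)$.

Near a point of $\Delta$, the rows of this determinant are the derivatives of order at most $k$ in each of the two variables. Consider a row of order at most $k/2$ in the second variable. By Taylor's formula, it is a combination of the rows in the first variable, up to terms vanishing to order $k/2$ along $\Delta$. There are $r_{k/2}\geq2^{-n}r$ such rows. So the determinant vanishes to order at least $2^{-n-1}kr\geq ck'$ along $\Delta$, and $(x,y)\notin B_c$.
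\end{proof}

For large $c$ we start from a dimension count. Note that $\dim V_k\otimes V_k$ is quadratic in the volume $P^n$, while the following bound is linear in it.

\begin{lemma}\label{count}
For a fixed positive integer $c$ and $k\gg0$,
$$\codim S_k(c)\leq\big(c^n(c+2)^n+o(1)\big)\frac{k^{2n}}{(n!)^2}\,P^n.$$
\end{lemma}
\begin{proof}
Apply Fact \ref{factcp}(1) with a general boundary $D\sim_\bQ(n+1)A$ and with $\alpha=P^{n-1}$. It shows that every subsheaf of $\Omega^1_Y$ has degree at most $P^n$. Fix $p\gg0$, and let $\gamma$ be a general complete intersection of $n-1$ members of $|pP|$. It lies in the open set where $Y\to\overline Y$ is an isomorphism. By the restriction theorem \cite{flenner}, applied on the normal variety $\overline Y$, the maximal slope of $\Omega^1_Y|_\gamma$ is at most $P\cdot\gamma$. So for $j<ck$ the bundle
$$\mathcal E_j=\Sym^j\Omega^1_Y\otimes\cO(2kP)$$
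has maximal slope at most $(c+2)k\,P\cdot\gamma$ on $\gamma$.

Take $n$ general members of $|pP|$. They meet in $p^nP^n=p\,P\cdot\gamma$ points, and the curves $\gamma$ cut out by hyperplanes in their span pass through these points and cover $Y$. A section of $\mathcal E_j$ vanishing to order greater than $(c+2)k/p$ at all these points vanishes on the general such $\gamma$, and so is zero. Therefore
$$h^0(\mathcal E_j)\leq\operatorname{rk}\mathcal E_j\cdot p^nP^n\binom{n+(c+2)k/p}{n}.$$
Filtering by the order of vanishing along $\Delta$ gives $\codim S_k(c)\leq\sum_{j<ck}h^0(\mathcal E_j)$. The ranks add up to $r_{ck-1}$, and the lemma follows.
\end{proof}

\begin{proposition}\label{largec}
For every positive integer $c$ there are constants $E$ and $C$, depending only on $n$ and $c$, with the following property. If $\eps(A)>E$, then every dominant subvariety $Z\subset B_c$ has dimension $n$ and satisfies
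$$(P\boxtimes P)^n\cdot Z\leq C\,P^n.$$
\end{proposition}
\begin{proof}
Put $c'=4c+1$ and $b=(c'(c'+2))^n+1$. For $x\in Y$, let $U_k(x)\subset V_k$ be the space of restrictions of elements of $S_k(c')$ to $\{x\}\times Y$. Let $x$ be very general, so that $u=\dim U_k(x)$ is as large as possible. A projection $V_k\to\bC^u$ which is injective on $U_k(x)$ is injective on $U_k(x')$ for general $x'$. It therefore embeds $S_k(c')$ in $V_k\otimes\bC^u$. By Lemma \ref{count},
\begin{equation}\label{codimU}
\codim U_k(x)\leq\frac{\codim S_k(c')}{\dim V_k}\leq b\,r_k\qquad\text{for }k\gg0.
\end{equation}

We claim that if $(x,y)\in B_c$ with $y$ very general, then
\begin{equation}\label{rankdrop}
\operatorname{rk}\big(U_k(x)\to J^k(kP)_y\big)<r_k/2\qquad\text{for }k\gg0.
\end{equation}
Write $r=r_k$, and suppose that the rank is $\rho\geq r/2$. Since $V_k$ generates $k$-jets at $y$, we can choose $\sigma_1,\ldots,\sigma_\rho\in S_k(c')$ and $s_{\rho+1},\ldots,s_r\in V_k$ such that the $k$-jets at $y$ of the $\sigma_i(x,\cdot)$ and the $s_i$ form a basis. Their Wronskian with respect to the second variable is a section of
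$$k\rho P\boxtimes\Big(krP+\frac{kr}{n+1}K_Y\Big).$$
It is nonzero at $(x,y)$, and it vanishes along $\Delta$ to order at least $\rho(c'-1)k\geq2ckr$. Multiply it, in the second variable, by a section of $krA$ which is nonzero at $y$. Since
$$\HH^0\Big(Y,krP+\frac{kr}{n+1}L\Big)=V_{kr+kr/(n+1)},$$
we obtain an element of $V_{k\rho}\otimes V_{kr+kr/(n+1)}$. After multiplying by further sections of multiples of $P$, we get an element of $S_{2kr}(c)$ which is nonzero at $(x,y)$. This contradiction proves the claim.

Suppose now that $\dim Z>n$. For very general $x$ we can then find $2b$ distinct very general points $y_i$ with $(x,y_i)\in Z$. If $E\geq2b$, then $V_k$ surjects onto $\bigoplus_iJ^k(kP)_{y_i}$ for $k\gg0$. By \eqref{rankdrop} the image of $U_k(x)$ has codimension greater than $b\,r_k$, contrary to \eqref{codimU}. So $\dim Z=n$.

It remains to bound the degree. Increase $E$ so that what we have just proved also applies to $2c'$. Then $Z$ is an irreducible component of $B_{2c'}$. For $k\gg0$ this set is the zero locus of the base ideal $\mathfrak b_k$ of $S_k(2c')$. Let $(x,y)\in Z$ be very general. We have
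$$S_k(2c')\cdot(V_k\otimes V_k)\subset S_{2k}(c'),$$
and $V_k$ generates $2k$-jets at $y$. So the image of $U_{2k}(x)$ in $\cO_{Y,y}/\mathfrak m_y^{2k+1}$ contains the image of the ideal $\mathfrak b_k|_{\{x\}\times Y}$. By \eqref{rankdrop}, this ideal has colength at least $r_{2k}/2\geq k^n/n!$ at $y$. As $(x,y)$ is very general, this colength is the length of $\cO_{Y\times Y,Z}/\mathfrak b_k$. The Samuel multiplicity $e_k$ of $\mathfrak b_k$ along $Z$ is at least this length, so $e_k\geq k^n/n!$.

Put $M=P\boxtimes P$. On a resolution of $\mathfrak b_k$ write $kM=\Theta+G$, where $G$ is the fixed divisor of $S_k(2c')$ and $\Theta$ is base point free. Let $G_Z$ be the part of $G$ whose components have image $Z$. The class $G_Z\cdot\Theta^{n-1}$ pushes forward to $e_k[Z]$; see \cite[4.3]{fulton}. Since $M$ and $\Theta$ are nef,
\begin{align*}
(kM)^{2n}-\Theta^{2n}&=\sum_{i=0}^{2n-1}G\cdot(kM)^i\cdot\Theta^{2n-1-i}\\
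&\geq G_Z\cdot(kM)^n\cdot\Theta^{n-1}\geq\frac{k^{2n}}{n!}\,M^n\cdot Z.
\end{align*}
On the other hand, the $S_k(2c')$ are the complete linear systems of the multiples of a divisor on the blow up of $\Delta$. By Lemma \ref{count} this divisor has volume at least $M^{2n}-C'P^n$, where $C'=\binom{2n}n(2c'(2c'+2))^n$. Since $M^{2n}=\binom{2n}n(P^n)^2$ and $P^n\geq E^n$, it is big once $E$ is large. By Fujita's theorem \cite[11.4.11]{pag}, its volume is $\limsup\Theta^{2n}/k^{2n}$. Hence $M^n\cdot Z\leq n!\,C'P^n$.
\end{proof}

The proposition bounds the degree of the correspondence $Z$, and also the amount by which it distorts $P$. We will need both.

\begin{corollary}\label{distortion}
In Proposition \ref{largec} we may choose $C$ so that both projections $p_1,p_2:Z\to Y$ have degree at most $C$, and so that on a resolution of $Z$
$$p_2^*P\leq C\,p_1^*P\qquad\text{and}\qquad p_1^*P\leq C\,p_2^*P.$$
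\end{corollary}
\begin{proof}
Each term of $(P\boxtimes P)^n\cdot Z$ is nonnegative, and $(p_i^*P)^n\cdot Z=\deg(p_i)P^n$. This bounds the degrees. It also gives $(p_1^*P)^{n-1}\cdot p_2^*P\leq C(p_1^*P)^n$ on $Z$. By Siu's criterion \cite[2.2.15]{pag}, the divisor $(nC+1)p_1^*P-p_2^*P$ is big. The other inequality is symmetric.
\end{proof}

\section{Removing ramification}

Let $\Omega$ be an algebraically closed field of transcendence degree $n$ over $\bC$. A \textit{model} is a smooth projective $n$-fold $Y$ with an embedding $\bC(Y)\subset\Omega$. We write $y\in Y(\Omega)$ for the corresponding generic point. Two models are \textit{$D$-commensurable} if the compositum of their function fields has degree at most $D$ over each.

A \textit{weight on $\Omega$} is a weighted variety $(T,\alpha)$ together with a $\bC$-embedding $\iota:\Omega\to\overline{\bC(T)}$. Given weights $(T_i,\alpha_i,\iota_i)$, we put $F_i=\bC(T_i)$. For a model $Y$ and a divisor $M$ on it, we write
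$$d_i(Y)=[F_i(\iota_iy):F_i],\qquad\delta_i(Y)=\delta(\iota_iy),\qquad h_i(M)=h_M(\iota_iy).$$

\begin{proposition}\label{remove}
For all positive integers $s$ and $D$ there is a constant $C=C(n,s,D)$ with the following property. Let $0<\theta\leq1$, and consider $s$ weights on $\Omega$ which are $\theta$-flat. Let $Y$ be a model and $H$ a big semiample divisor on it, such that
\begin{equation}\label{hyp}
d_i(Y),\ \delta_i(Y),\ h_i(H)\leq D\qquad\text{for all }i
\end{equation}
and $\eps(H)\geq C\theta^{-C}$. Then there is a model $Y'$, which is $C$-commensurable with $Y$, such that
$$\delta_i(Y')\leq C\theta\qquad\text{for all }i.$$
If $s=1$, we may also arrange that $\iota_1$ takes every conjugate of $y$ over $\bC(Y')$ to a conjugate of $\iota_1y$ over $F_1$.
\end{proposition}

The essential point is that $C$ does not depend on $\theta$. We reach $Y'$ by repeating the following step, which improves one weight and worsens the others by at most a bounded factor.

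\begin{lemma}\label{step}
There is a constant $D'=D'(n,D)\geq D$ with the following property. Suppose that the weights are $\theta$-flat with $0<\theta\leq1$, that \eqref{hyp} holds, that $\eps(H)\geq D'/\theta$, and that $\delta_j(Y)>\theta$ for some $j$. Then there are a model $Y'$, which is $D'$-commensurable with $Y$, and a big semiample divisor $H'$ on it, such that:
\begin{enumerate}
\item $d_j(Y')\leq d_j(Y)/2$;
\item $\delta_i(Y')+\theta\leq D'(\delta_i(Y)+\theta)$ for all $i$;
\item $(Y',H')$ satisfies \eqref{hyp} with $D'$ in place of $D$, and $\eps(H')\geq\theta\eps(H)/D'$;
\item $\bC(Y')$ is the field of definition of a finite set $Q\subset Y(\Omega)$ containing $y$, and $\iota_j(Q)$ consists of conjugates of $\iota_jy$ over $F_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof, bounded means bounded in terms of $n$ and $D$. Put $A=\theta H$, and replace $Y$ by a higher model on which the positive part $P$ of $(Y,A)$ is defined. By flatness,
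\begin{equation}\label{heightP}
h_i(P)\leq h_i(K_Y)+(n+1)\theta h_i(H)\leq(n+2)D\,\big(\delta_i(Y)+\theta\big)
\end{equation}
for every $i$.

Let $q=\iota_jy$. Apply Lemma \ref{collide} to the set of conjugates of $q$ over $F_j$. By Galois invariance there is a conjugate $q'\neq q$ with
$$\langle q,q'\rangle\geq\frac{\delta_j(Y)}{D^2D!}.$$
Since $\delta_j(Y)>\theta$, inequality \eqref{heightP} gives $h_P(q)+h_P(q')\leq4(n+2)D\,\delta_j(Y)$. So \eqref{liouville} forces $(q,q')\in B_c$ for $c=4(n+2)D^3D!+1$. The locus $Z\subset Y\times Y$ of $(q,q')$ is dominant. If $D'$ is large, Corollary \ref{distortion} applies to it, with a bounded constant $C_0$.

Consider the graph on the conjugates of $q$ whose edges are the Galois translates of $\{q,q'\}$. Let $Q$ be the connected component of $q$, and let $e\geq2$ be its cardinality. Each edge, suitably ordered, is a generic point of $Z$. So the points of $Q$ are algebraic over $\iota_j\bC(Y)$, and we may regard $Q$ as a subset of $Y(\Omega)$. Let $Y'$ be a resolution of the locus of the cycle $\sum_{v\in Q}v$ in $\Sym^eY$. The point $y$ has degree at most $e$ over $\bC(Y')$, so $Y'$ is a model, and (4) holds. The Galois group permutes the components of the graph transitively. Hence $d_j(Y')=d_j(Y)/e$, which gives (1).

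Let $\Sigma\subset Y(\Omega)$ be the set of points which can be reached from $y$ in at most $D$ steps, each step being a generic point of $Z$ or of its transpose. It contains $Q$, is stable under $\Gal(\Omega/\bC(Y))$, and has at most $(2C_0+1)^D$ elements. Let $W$ be a model of the field generated by $\Sigma$, on which the points of $\Sigma$ and the map to $Y'$ are morphisms. Its degrees over $Y$ and $Y'$ are bounded. This gives the commensurability, and bounds $d_i(W)$ and $d_i(Y')$. By Corollary \ref{distortion} we have $v^*P\leq C_0^D\,y^*P$ on $W$ for all $v\in\Sigma$. Therefore
\begin{equation}\label{allweights}
h_i(v^*P)\leq C_0^D\,h_i(P)\qquad\text{for all }v\in\Sigma\text{ and all }i.
\end{equation}
Lemmas \ref{collide} and \ref{smallc} now give
\begin{align*}
\delta_i(Y')\leq\delta_i(W)&\leq\delta_i(Y)+d_i(W)\sum_{v\neq v'\in\Sigma}\langle\iota_iv,\iota_iv'\rangle\\
&\leq\delta_i(Y)+2^{n+2}C_0^D\,|\Sigma|^2\,d_i(W)\,h_i(P).
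\end{align*}
Together with \eqref{heightP}, this proves (2) and bounds $\delta_i(Y')$.

Finally, $P\boxtimes\cdots\boxtimes P$ descends to a semiample $\bQ$-Cartier divisor on $\Sym^eY$. Let $H'$ be its pullback to $Y'$. On $W$ it becomes $\sum_{v\in Q}v^*P$. So $H'$ is big, and $h_i(H')$ is bounded by \eqref{heightP} and \eqref{allweights}. By Lemma \ref{sesh},
$$\eps(H')\geq\frac{\eps(P)}{\deg(W/Y')}\geq\frac{\theta\,\eps(H)}{\deg(W/Y')}.$$
This proves (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{remove}]
For $j=1,\ldots,s$ in turn, apply Lemma \ref{step} as long as $\delta_j>\theta$. Each application at least halves $d_j$, and $d_j=1$ implies $\delta_j=0$. So the total number of steps, and all the successive values of $D'$, are bounded in terms of $n$, $s$ and $D$. By part (3) of the lemma, its hypothesis on the Seshadri constant holds throughout if $C$ is large. At the end of the $j$-th round we have $\delta_j\leq\theta$. By part (2), the later steps multiply $\delta_j+\theta$ by a bounded factor.

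Let $s=1$, and let $y=y_0,y_1,\ldots,y_m$ be the generic points of the successive models. Let $g$ be an automorphism of $\Omega$ fixing $y_m$. Suppose that $\iota_1gy_l$ is conjugate to $\iota_1y_l$ over $F_1$. By part (4) it is then a cycle made of conjugates of $\iota_1y_{l-1}$, and $\iota_1gy_{l-1}$ is one of its points. The last assertion follows by descending induction on $l$.
\end{proof}

\section{Proofs of the theorems}

We say that a generic point $x$ of $X$ over a weighted variety has \textit{positive height} if $h_M(x)>0$ for a big divisor $M$. On a common model, any big divisor is at least a positive multiple of any other. So this notion does not depend on $M$, and it is preserved by generically finite dominant rational maps. We prove Theorem \ref{thmsym} by lowering the degree of such a point one quotient at a time.

\begin{proposition}\label{quotient}
For every $d$ there is a constant $g(n,d)$ with the following property. Let $(T,\alpha)$ be $0$-flat and $F=\bC(T)$. Let $X$ be a smooth projective $n$-fold of general type, and $x\in X(\overline F)$ a generic point of positive height and degree at most $d$. Then there is a dominant generically finite map $X\dashrightarrow X_1$ of degree at most $g(n,d)$ such that either $X_1$ is uniruled, or the image of $x$ in $X_1$ has smaller degree than $x$.
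\end{proposition}
\begin{proof}
By \cite{hm}, \cite{takayama}, \cite{tsuji} there is an integer $m$, depending only on $n$, such that $|mK_X|$ is birational. After blowing up we may assume that its moving part $H\leq mK_X$ is base point free. By flatness $0<h_{K_X}(x)\leq\delta(x)$. Rescale $\alpha$ so that $\delta(x)=1$. Then $h_H(x)\leq m$.

We will choose $\theta>0$ small in terms of $n$ and $d$. By Proposition \ref{smallsesh} we may assume that $\eps(H)$ exceeds any given function of $n$, $d$ and $\theta$, since otherwise the first alternative holds. Embed $\bC(X)$ in $\overline F$ by means of $x$, and let $\Omega\subset\overline F$ be its algebraic closure.

\smallskip
\textit{Step 1: replacing $T$ by a variety commensurable with $X$.} Apply Proposition \ref{remove} to $X$ and the single weight $(T,\alpha)$. We get a constant $C_1=C_1(n,d)$ and a model $Y$, which is $C_1$-commensurable with $X$, such that $\delta(y)\leq C_1\theta$ and
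\begin{equation}\label{conj}
\text{every conjugate of $x$ over $\bC(Y)$ is a conjugate of $x$ over $F$.}
\end{equation}
Make $Y$ a weighted variety by setting $\beta\cdot M=h_M(y)$. We have $\beta\cdot K_Y\leq\delta(y)$, so $(Y,\beta)$ is $C_1\theta$-flat by Lemma \ref{flat}(1). The algebraic closure of $\bC(Y)$ is $\Omega$. Write $\delta'$ and $h'$ for the functions attached to $(Y,\beta)$.

We check that $x$ is still substantially ramified over $Y$. Let $B\subset Y$ be the reduced branch divisor of the normalisation of $Y$ in $\bC(x,y)$, so that $\delta'(x)=h_B(y)$. By purity this cover is \'etale away from $B$. Let $\Gamma\subset T$ be a prime divisor which ramifies in $F(x)$ but not in $F(y)$. Some prime divisor of $F(y)$ above $\Gamma$ then ramifies in $F(x,y)$, and so $y$ maps it into $B$. Summing over $\Gamma$ gives
$$1=\delta(x)\leq\delta(y)+[F(y):F]\,h_B(y)\leq C_1\theta+C_1d\,\delta'(x).$$
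For small $\theta$ we get $\delta'(x)\geq1/(2C_1d)$. Rescale $\beta$ so that $\delta'(x)=1$. Then $(Y,\beta)$ is $\theta'$-flat with $\theta'=2C_1^2d\,\theta$, and we may assume that $\theta'\leq1$. In particular $h'_H(x)\leq2m$. By \eqref{conj}, the point $x$ has degree at most $d$ over $\bC(Y)$.

\smallskip
\textit{Step 2: treating all conjugates at once.} Let $G=\Gal(\Omega/\bC(X))$, and let $G_0\subset G$ be the stabiliser of $y$. Write $G=G_0g_1\cup\cdots\cup G_0g_s$ with $s\leq C_1$. Consider the $s$ weights $(Y,\beta,g_i)$ on $\Omega$. Since $g_i$ fixes $x$, they satisfy
$$d_i(X)\leq d,\qquad\delta_i(X)=1,\qquad h_i(H)\leq2m.$$
Proposition \ref{remove} gives a constant $C_2=C_2(n,d)$ and a model $Z$, which is $C_2$-commensurable with $X$, whose generic point satisfies $\delta'(g_iz)\leq C_2\theta'$ for all $i$. Let $z_1,\ldots,z_e$ be the $G$-orbit of $z$, so that $e\leq C_2$. The group $G_0$ fixes $\bC(Y)$ and therefore preserves $\delta'$. Hence $\delta'(z_l)\leq C_2\theta'$ for every $l$.

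Let $X_1$ be a resolution of the locus of the cycle $x_1=z_1+\cdots+z_e$ in $\Sym^eZ$. This cycle is fixed by $G$, so $\bC(X_1)\subset\bC(X)$. Moreover
$$[\bC(X):\bC(X_1)]\leq[\bC(x,z):\bC(x_1,z)]\cdot[\bC(x_1,z):\bC(x_1)]\leq C_2^2.$$
By subadditivity $\delta'(x_1)\leq C_2^2\theta'$. As $C_1$ and $C_2$ do not depend on $\theta$, we can choose $\theta$ so that this is less than $1=\delta'(x)$. Then $\bC(y,x_1)\neq\bC(y,x)$, so $x$ has a conjugate $x'\neq x$ over $\bC(y,x_1)$. By \eqref{conj}, the point $x'$ is also a conjugate of $x$ over $F$. It has the same image in $X_1$ as $x$. Therefore $[F(x_1):F]<[F(x):F]$.
\end{proof}

\subsection{The proof of Theorem \ref{thmsym}}

Let $T$ be a resolution of the given subvariety and $F=\bC(T)$. The generic cycle is $x_1+\cdots+x_d$, where each $x_i\in X(\overline F)$ has degree at most $d$. The sweeping condition says exactly that every $x_i$ is generic. In particular $\dim T\geq n$.

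Choose $\alpha$ as in Lemma \ref{flat}(2). An ample divisor $M$ on $X$ induces an ample divisor on $\Sym^dX$, whose pullback to $T$ is big. A nonzero movable class is positive on big divisors, so $\sum_ih_M(x_i)>0$. Thus one of the $x_i$ has positive height.

Apply Proposition \ref{quotient} to this point, then to its image, and so on, for as long as the variety obtained is of general type. The degree of the point cannot drop $d$ times. So after at most $d$ steps we reach a variety which is not of general type. We may take $f(n,d)=\max_{j\leq d}g(n,j)^j$.\qed

\subsection{The proof of Theorem \ref{thmcov} and of the corollaries}

Let $d=\cg(X)$. By \cite[2.1]{gk} there is a covering family $\cC\to U$ of $d$-gonal curves. After a generically finite base change, their pencils define a map $\cC\to U\times\bP^1$ of degree $d$. Pushing its fibres forward to $X$ gives a map $U\times\bP^1\to\Sym^dX$, which is nonconstant on the general $\{u\}\times\bP^1$. The closure of the image is therefore uniruled. It is sweeping because $\cC$ is irreducible and dominates $X$. Theorem \ref{thmcov} now follows from Theorem \ref{thmsym}.

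For Corollary \ref{cordescent} we may assume $X$ smooth. Let $W\dashrightarrow T$ have degree $d=\ngt(W)$, with $T$ not of general type. Its fibres define a map $T\dashrightarrow\Sym^dX$ with sweeping image. The image has dimension at least $n$, so the map is generically finite. Hence the image is not of general type, and Theorem \ref{thmsym} applies.

For Corollary \ref{corarith}, let $k$ be the number field. The $k$-variety $X$ has countably many proper closed subsets. So there is a sequence of closed points, all of the same degree $e\leq d$, of which every proper closed subset contains only finitely many. They define $k$-points of $\Sym^eX$. Let $T$ be a positive dimensional component of their closure. It has dense $k$-points, so it is geometrically irreducible and, by the conjecture, not of general type. If $T_\bC$ were not sweeping, it would lie in $X'+\Sym^{e-1}X$ for a proper closed subset $X'$ defined over $\overline k$. The union of the conjugates of $X'$ would then contain infinitely many points of our sequence. So $T_\bC$ is sweeping, and Theorem \ref{thmsym} applies.\qed

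\subsection{The proof of Theorem \ref{thmsurf}}

Let $S\dashrightarrow S'$ be a dominant map of degree $e=\ngt(S)$, with $S'$ smooth and not of general type. Taking preimages of curves gives $\cg(S)\leq e\cg(S')$. It also gives $\cng(S)\leq e\cng(S')$, since on a surface any two dimensional family of distinct integral curves is connecting.

By the classification of surfaces, $S'$ is birational to a K3 surface, an abelian surface, or a surface fibred over a curve in curves of genus at most one. A K3 surface carries a two dimensional family of curves of geometric genus two \cite{cg}, so it has $\cng\leq2$. An abelian surface is dominated by the Jacobian of a genus two curve or by a product of elliptic curves, so it has $\cg\leq2$ and $\cng\leq4$. In all cases $\cg(S')\leq2$. With Theorem \ref{thmcov} this proves (1).

In the situation of (2) we have $\cg(S)\leq d$, so $e\leq f(2,d)$. It is enough to show that $\cng(S')\leq4d$, and only the case of a fibration $S'\to B$ remains. Blow up $S$ so that $S\to S'$ is a morphism. Since $S$ is smooth the exceptional curves are rational, so the hypothesis on chains is preserved. Some link of a chain joining two general points must dominate $B$. Hence $S'$ has a multisection of gonality at most $d$. Let $D$ be its normalisation. The surface $S'\times_BD$ has a section over $D$, so it has a rational map of degree at most two onto $D\times\bP^1$. Its degree of irrationality is thus at most $2d$. It dominates $S'$, so $\cng(S')\leq2d$.

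For (3), let $\mathcal S\to U$ be the family and let $p,q\in S$. By the countability argument of \cite[2.1, 2.2]{gk}, there is a family $\cC\to W$ of curves of gonality at most $d$ in the fibres of $\mathcal S\to U$ such that $\cC\times_W\cC\to\mathcal S\times_U\mathcal S$ is dominant. Take a general curve in $\mathcal S\times_U\mathcal S$ through $(p,q)$ and lift it after a finite base change. We obtain, over the fraction field of a discrete valuation ring, a curve of gonality at most $d$ with two points specialising to $p$ and $q$. Choose a semistable model of this curve which maps to $\mathcal S$. Its special fibre is connected, and each component has gonality at most $d$, as shown in the proof of \cite[2.2]{gk}. Its image is a chain of curves of gonality at most $d$ joining $p$ to $q$, so (2) applies.\qed

\end{document}
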